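\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sym}{\mathrm{sym}}
\newcommand{\area}{\mathrm{area}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Quantum correlations at arbitrary times on arithmetic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the high-energy limit of the two-point correlation function of the wave group on a compact arithmetic surface, with no restriction on the time. The limit is the classical correlation function convolved with Hecke-twisted spectral form factors. Thus correlations dissipate unless the spectrum produces a revival. At frequency $T$ we exclude revivals up to time $(4-\epsilon)\log T$, and up to $(6-\epsilon)\log T$ for almost all $T$.

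These results come from a classification of the quantum limits of the kernels of operators that are diagonal in the Hecke basis. The Hecke operators force such a limit to satisfy a second order differential equation, and we prove that a joining of geodesic flows which satisfies this equation is algebraic.
\end{abstract}

\maketitle

\section{Introduction}

Quantum chaos asks which statistical properties of a chaotic flow survive quantisation. For stationary states the expected answer is the Quantum Unique Ergodicity conjecture of Rudnick and Sarnak \cite{RS}. It is known for Hecke--Maa{\ss} forms by work of Lindenstrauss \cite{Lin} and Soundararajan \cite{So}. Holowinsky and Soundararajan \cite{HS} proved its holomorphic analogue, and Constantinescu \cite{Co} and Huang \cite{Hu} showed that the correlation of two different holomorphic eigenforms tends to zero.

Let $\OO$ be a maximal order in an indefinite quaternion division algebra over $\Q$ of discriminant $N$, and let $\Gamma$ be the image of its norm one units in $G=\mathrm{PSL}_2(\R)$. Put $X=\Gamma\backslash\H$ and $Y=\Gamma\backslash G$, and let $\mu_Y$ be the Haar probability measure on $Y$. Let $\{u_j\}$ be an orthonormal basis of Hecke--Maa{\ss} forms on $X$, with eigenvalues $\frac14+r_j^2$. Fix $W>0$ and write
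\[
J=J_T=\{j:|r_j-T|\le W\},
\]
so that $|J|\ll T$. For single pairs of forms we have the following.

\begin{theorem}[Lindenstrauss \cite{Lin}, Zelditch \cite{Ze04}]\label{known}
If $\phi\in C(X)$ has mean zero, then $\max_{j,k\in J}|\ip{\phi u_j}{u_k}|\to0$ as $T\to\infty$.
\end{theorem}

The time evolution of an observable involves all these correlations at once. For a nonzero real $h\in C_c(-W,W)$ and $\phi_1,\phi_2\in C(X)$ of mean zero, the correlation function at time $t$ is
\begin{equation}\label{Ct}
C_T(t)=\frac{\sum_{j,k}h(r_j-T)h(r_k-T)e^{it(r_j-r_k)}\ip{\phi_1u_j}{u_k}\overline{\ip{\phi_2u_j}{u_k}}}{\sum_jh(r_j-T)^2}.
\end{equation}
For bounded $t$ it is governed by the geodesic flow; this is the quantum mixing of Zelditch \cite{Ze96}. Egorov's theorem is available up to the Ehrenfest time $\log T$, see \cite{DJ}, so by sharing the time between $\phi_1$ and $\phi_2$ one can hope to reach $2\log T$. What happens afterwards is a basic problem of the subject, which motivates \cite{AZ} and \cite{GH}. Random matrix models relate the late behaviour to the spectral form factor \cite{BH}. We know of no earlier theorem describing \eqref{Ct} at arbitrary individual times on a closed hyperbolic surface.

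We prove such a theorem here, and the phases $e^{itr_j}$ may be replaced by any coefficients. Let $b\in\ell^2(J)$ be a unit vector, let $\psi_j$ be the microlocal lift of $u_j$ to $Y$ (see Section \ref{lifts}), and set
\begin{equation}\label{kernel}
\Psi(x,y)=\sum_{j\in J}b_j\psi_j(x)\overline{\psi_j(y)},\qquad \mu_b=|\Psi|^2\,\mu_Y\times\mu_Y .
\end{equation}
The Hecke correspondences of $Y$ are indexed by a set $\NN$ of nonzero integers. The $n$th one has degree $d_n$ and defines an operator $T_n$ with eigenvalues $\lambda_j(n)$. Let $\mu_{n,s}$ be the uniform probability measure on this correspondence, shifted in the second variable by the geodesic flow $a_s$. Precise definitions are in Section \ref{notation}. The \emph{form factors} of $b$ are
\[
F_n(s)=\rho^{-1/2}\sum_{j\in J}b_j\lambda_j(n)e^{-isr_j},\qquad \rho=\frac{\area(X)\,T}{2\pi}.
\]
By Cauchy--Schwarz, each $|F_n|$ is bounded and Lipschitz, uniformly in $T$ and $b$. So every sequence of pairs $(T,b)$ with $T\to\infty$ has a subsequence along which, for some functions $\kappa_n$,
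\begin{equation}\label{kappa}
\tfrac1{2\pi}|F_n(s)|^2\to\kappa_n(s)\quad\text{locally uniformly, for every }n\in\NN.
\end{equation}

\begin{theorem}\label{main}
Along any sequence with $T\to\infty$ that satisfies \eqref{kappa}, the total mass $\kappa=\sum_n\int\kappa_n$ is at most $1$, and
\begin{equation}\label{classification}
\mu_b\to(1-\kappa)\,\mu_Y\times\mu_Y+\sum_{n\in\NN}\int_\R\kappa_n(s)\,\mu_{n,s}\,ds .
\end{equation}
In particular, if $\phi_1,\phi_2\in C(X)$ have mean zero, then
\begin{equation}\label{base}
\sum_{j,k\in J}b_j\overline{b_k}\ip{\phi_1u_j}{u_k}\overline{\ip{\phi_2u_j}{u_k}}\to\sum_{n\in\NN}\frac1{\sqrt{d_n}}\int_\R\kappa_n(s)\int_YT_n\phi_1(x)\overline{\phi_2(xa_s)}\,d\mu_Y(x)\,ds .
\end{equation}
\end{theorem}

\begin{remark}
Take $b_j$ proportional to $h(r_j-T)e^{itr_j}$, where $t=t(T)$ is arbitrary. The theorem says that all pairs of observables on $Y$ decorrelate at time $t$ if and only if all form factors tend to zero. Some condition is necessary, because Dirichlet's theorem gives arbitrarily large $t$ with $e^{itr_j}$ close to $1$ for all $j\in J$.
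\end{remark}

\begin{remark}
The form factors tend to zero whenever $b$ is supported on $o(T)$ indices. Hence
$\sum_{j,k\in\mathcal F}|\ip{\phi u_j}{u_k}|^2=o(|\mathcal F|)$
for $\phi$ of mean zero and every $\mathcal F\subset J$ of size $o(T)$. Theorem \ref{known} is the case $|\mathcal F|\le2$.
\end{remark}

Our second result has no hypothesis on the form factors.

\begin{theorem}\label{times}
Let $\phi_1,\phi_2\in C(X)$ have mean zero, fix $\epsilon>0$, and let $T\to\infty$.
\begin{enumerate}
\item If $\phi_1,\phi_2$ are distinct members of the basis $\{u_j\}$, then $\sup_{t\in\R}|C_T(t)|\to0$.
\item If $t\to\infty$ and $t\le(4-\epsilon)\log T$, then $C_T(t)\to0$.
\item If $t\to\infty$ and $t\le(6-\epsilon)\log T$, then $\frac1T\int_T^{2T}|C_{T'}(t)|\,dT'\to0$.
\end{enumerate}
\end{theorem}

\begin{remark}
We obtain no rate of convergence, and we do not treat the evolution of a single wave packet. The proof uses the geodesic flow and the discreteness of the spectrum, so it covers neither holomorphic forms nor the modular surface.
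\end{remark}

A limit $\mu$ of the measures $\mu_b$ is a joining of the geodesic flow with itself (Section \ref{lifts}). This alone says little, as the flow is Bernoulli. We proceed in three steps.
\begin{itemize}
\item In Section \ref{separation} we show that observables from different automorphic representations have their matrix entries on almost disjoint sets of pairs $(j,k)$. It follows that $(\Omega_1-\Omega_2)\mu=0$, where $\Omega_i$ is the Casimir operator in the $i$th variable. The idea of separating two families of periods by the bias they impose on Hecke eigenvalues comes from Blomer--Brumley \cite{BB} and from the mollifier argument of Blomer, Brumley and Radziwi\l\l{} described in \cite[\S1.4]{AB}. We need it in operator norm, with no exceptional forms.
\item In Section \ref{joinings} we show that this equation makes almost every ergodic component of $\mu$ invariant under a unipotent flow, so that Ratner's theorem applies. This is the main new idea.
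\item In Section \ref{singular} we use the spectral gap of the Hecke operators to compute the weight of each $\mu_{n,s}$.
\end{itemize}
We bound the form factors in Section \ref{formfactors}, and we prove Theorems \ref{main} and \ref{times} in Section \ref{proofs}.

\section{Notation}\label{notation}

Inner products on compact quotients are taken with respect to Haar probability measure, and $dg$ is the Haar measure on $G$ that induces $\mu_Y$. We write $\pi$ for right translation. The matrices
\[
H=\tfrac12\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad U=\begin{pmatrix}0&1\\0&0\end{pmatrix},\quad V=\begin{pmatrix}0&0\\1&0\end{pmatrix},\quad Z=\tfrac12(U-V),\quad E^\pm=H\pm\tfrac i2(U+V)
\]
act as left-invariant vector fields. Put $a_s=\exp(sH)$ and $k_\theta=\exp(\theta Z)$, with $\theta\in\R/2\pi\mathbb Z$. A function has weight $2m$ if $k_\theta$ acts on it by $e^{im\theta}$. The Casimir operator is
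\[
\Omega=H^2+\tfrac12(UV+VU)=\tfrac12(E^+E^-+E^-E^+)-Z^2 .
\]

Let $\NN$ be the set of nonzero integers not divisible by $p^2$ for any $p\mid N$. For $n\in\NN$, let $\OO(n)$ be the set of primitive elements of $\OO$ of reduced norm $n$, modulo $\pm1$. By strong approximation it is a single double coset $\Gamma\gamma_n\Gamma$, and
\[
d_n=|\Gamma\backslash\OO(n)|=\prod_{p^e\|n,\ p\nmid N}p^{e-1}(p+1).
\]
The sets $\OO(n)$ with $n>0$ partition the commensurator of $\Gamma$ in $G$. For $\gamma\in\OO(n)$ and $x\in G$, let $\gamma\cdot x\in G$ be the class of $\gamma x$ if $n>0$, and of $\gamma x\,\diag(-1,1)$ if $n<0$. We define
\[
T_nf(x)=\frac1{\sqrt{d_n}}\sum_{\gamma\in\Gamma\backslash\OO(n)}f(\gamma\cdot x),\qquad
\mu_{n,s}(\Phi)=\frac1{d_n}\int_Y\sum_{\gamma\in\Gamma\backslash\OO(n)}\Phi(\gamma\cdot x,xa_s)\,d\mu_Y(x).
\]
The $T_n$ are self-adjoint and commute with each other and with $\Omega$. They include the Atkin--Lehner involutions and the reflection $T_{-1}$, and we take $T_nu_j=\lambda_j(n)u_j$ for all $n\in\NN$. For $n>0$, the operator $T_n$ commutes with $\pi$. We have $T_mT_n=T_{mn}$ for coprime $m,n$, and for $p\nmid N$
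\begin{equation}\label{hecke}
T_p^2=1+c_pT_{p^2},\qquad T_{p^2}^2=1+c_p'T_{p^2}+c_p''T_{p^4},\qquad c_p,c_p',c_p''\in[0,1].
\end{equation}
For $n>0$ put $\Gamma_n=\Gamma\cap\gamma_n^{-1}\Gamma\gamma_n$ and $Y_n=\Gamma_n\backslash G$. The group $\Gamma_n$ comes from an Eichler order.

By the Jacquet--Langlands correspondence, a Hecke eigenfunction $f$ of mean zero on $Y_n$ gives a self-dual cuspidal representation of $\mathrm{GL}_2$. The bound of Kim and Sarnak \cite{KS} then gives
\begin{equation}\label{KS}
\lambda_f(p^e)\ll_e p^{7e/64}\qquad(p\nmid nN).
\end{equation}
If $f$ and $f'$ give different representations, then $L(s,f\times f)$ and $L(s,f'\times f')$ have poles at $s=1$, while $L(s,f\times f')$ does not. Taking logarithms, and using \eqref{KS} for the higher prime powers, we get
\begin{equation}\label{RS}
\sum_p\frac{(\lambda_f(p)-\lambda_{f'}(p))^2}{p+1}=\infty .
\end{equation}

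\section{Microlocal lifts}\label{lifts}

We use the construction of Zelditch and Wolpert, in the form given in \cite[\S2]{BL}. For $j\in J$, define orthonormal functions $u_{j,m}$ of weight $2m$ by
\[
u_{j,0}=u_j,\qquad E^\pm u_{j,m}=(\tfrac12+ir_j\pm m)u_{j,m\pm1}.
\]
With $L=\lfloor\log T\rfloor$, put
\[
\psi_j=(2L+1)^{-1/2}\sum_{|m|\le L}u_{j,m}.
\]
The $\psi_j$ are orthonormal, so $\mu_b$ is a probability measure. Since $T_{-1}u_{j,m}=\lambda_j(-1)u_{j,-m}$, we have $T_n\psi_j=\lambda_j(n)\psi_j$ for all $n\in\NN$.

For $f\in C(Y)$ consider the $J\times J$ matrices
\[
M(f)_{kj}=\ip{f\psi_j}{\psi_k},\qquad M_{m',m}(f)_{kj}=\ip{fu_{j,m}}{u_{k,m'}}.
\]
Their operator norms are at most $\|f\|_\infty$, and error terms for matrices will refer to this norm. Put $R=\diag(r_j-T)$ and $B=\diag(b_j)$. In terms of the Hilbert--Schmidt inner product,
\begin{equation}\label{HSform}
\mu_b(f\otimes\overline{f'})=\sum_{j,k}b_j\overline{b_k}M(f)_{kj}\overline{M(f')_{kj}}=\ip{M(f)B}{BM(f')}.
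\end{equation}

\begin{lemma}\label{egorov}
If $f\in C^\infty(Y)$ has weight $2l$, then
\[
M(f)=M_{l,0}(f)+o(1),\qquad M(Hf)=i[R,M(f)]+o(1).
\]
\end{lemma}

\begin{proof}
The adjoint of $E^+$ is $-E^-$. Evaluating $\ip{E^+(fu_{j,m})}{u_{k,m+l+1}}$ by adjointness and by the product rule, we find that for $|m|\le L$
\[
iT\,M_{m+l,m}(f)=iT\,M_{m+l+1,m+1}(f)+O(L).
\]
Hence $M_{m+l,m}(f)=M_{l,0}(f)+O(L^2/T)$. Averaging over $m$ gives the first formula.

Next, $\Omega(fu_j)=(\Omega f)u_j+f\,\Omega u_j+E^+f\,E^-u_j+E^-f\,E^+u_j$. We pair this with $u_{k,l}$ and use $\diag(r_j^2)=T^2+2TR+R^2$, which gives
\[
-2T[R,M_{l,0}(f)]=iT\big(M_{l,-1}(E^+f)+M_{l,1}(E^-f)\big)+O(1).
\]
By the first part of the proof, the last bracket is $2M(Hf)+o(1)$.
\end{proof}

The first formula shows that $|\psi_j|^2\mu_Y$ has the same limits as the usual microlocal lift, and the same holds on each $Y_n$. Lindenstrauss's theorem \cite[Theorem 1.4]{Lin} therefore takes the following form. Let $v$ run through eigenfunctions on $\Gamma_n\backslash\H$ of the Laplacian and of all $T_p$ with $p\nmid nN$, with $\|v\|\ll1$ and spectral parameter $T+O(1)$. Let $\psi$ be the lift of $v$. Then for fixed $\varphi\in C(Y_n)$,
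\begin{equation}\label{que}
\ip{\varphi\psi}{\psi}=\|v\|^2\ip{\varphi}{1}+o(1).
\end{equation}

\begin{lemma}\label{isjoining}
Every limit $\mu$ of the measures $\mu_b$ has both marginals equal to $\mu_Y$, and is invariant under $(x,y)\mapsto(xa_t,ya_t)$.
\end{lemma}

\begin{proof}
Both marginals of $\mu_b$ are $\sum|b_j|^2|\psi_j|^2\mu_Y$, which tends to $\mu_Y$ by \eqref{que}. The map $i[R,\cdot\,]$ is skew-adjoint for the Hilbert--Schmidt product, and $R$ commutes with $B$. So \eqref{HSform} and Lemma \ref{egorov} give $\mu(Hf\otimes\overline{f'}+f\otimes\overline{Hf'})=0$ for smooth $f,f'$ of pure weight. Such products span a dense subspace of $C^\infty(Y\times Y)$.
\end{proof}

\begin{lemma}\label{twisted}
Let $n>0$ be coprime to $N$, and let $f\in C^\infty(Y)$ be a unit vector with $T_nf=\lambda_f(n)f$. Uniformly for $j\in J$,
\[
\ip{T_n(f\psi_j)}{f\psi_j}=d_n^{-1/2}\lambda_f(n)\lambda_j(n)+o(1).
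\]
\end{lemma}

\begin{proof}
For a function $\Phi$ on $Y$, put $\Phi^*(x)=\Phi(\gamma_nx)$. This is a function on $Y_n$, and $\ip{T_n\Phi}{\Phi}=d_n^{1/2}\ip{\Phi^*}{\Phi}$. Apply \eqref{que} to $v=u_j^*+zu_j$ for $z^4=1$, with $\varphi=f^*\overline f$. Polarisation gives
\[
\ip{f^*\psi_j^*}{f\psi_j}=\ip{f^*}{f}\ip{\psi_j^*}{\psi_j}+o(1)=d_n^{-1}\lambda_f(n)\lambda_j(n)+o(1).\qedhere
\]
\end{proof}

The form factors enter through the functions
\[
P_n(g)=\sum_{j\in J}b_j\lambda_j(n)\ip{\psi_j}{\pi(g)\psi_j}\qquad(g\in G).
\]

\begin{lemma}\label{coefficient}
Assume \eqref{kappa}. For $w\in C_c(G)$ we have
$\int_Gw|P_n|^2\,dg\to\int_\R w(a_s)\kappa_n(s)\,ds$.
\end{lemma}

\begin{proof}
Write $g=k_\alpha a_sk_\beta$ with $s>0$, so that
\[
dg=\frac{2\pi\sinh s}{\area(X)}\,\frac{d\alpha}{2\pi}\,ds\,\frac{d\beta}{2\pi}.
\]
Since $\sum|b_j\lambda_j(n)|\ll T^{1/2}$, the range $s\le T^{-2/3}$ contributes $O(T^{-1/3})$. Suppose that $T^{-2/3}\le s\ll1$. In the circle model of the principal series, $\psi_j$ is the real even function $q(\theta)=(2L+1)^{-1/2}\sum_{|m|\le L}e^{im\theta}$, and
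\[
\ip{\pi(g)\psi_j}{\psi_j}=\frac1{2\pi}\int_0^{2\pi}(\cosh s-\sinh s\cos\theta)^{-\frac12-ir_j}q(\theta_s+\beta)q(\theta-\alpha)\,d\theta .
\]
Here $\theta\mapsto\theta_s$ is a smooth family of diffeomorphisms fixing $0$ and $\pi$. The phase divided by $s$ is smooth up to $s=0$, and its only critical points are the nondegenerate points $0$ and $\pi$. Stationary phase with large parameter $r_js$ evaluates the integral as
\[
(2\pi T\sinh s)^{-1/2}\Big(e^{ir_js-i\pi/4}q(\alpha)q(\beta)+e^{-ir_js+i\pi/4}q(\alpha+\pi)q(\beta+\pi)+O\big(L^{O(1)}T^{-1/3}\big)\Big).
\]
Conjugating and summing over $j$, we obtain
\[
\Big(\frac{2\pi\sinh s}{\area(X)}\Big)^{1/2}P_n(g)=\frac{e^{i\pi/4}F_n(s)q(\alpha)q(\beta)+e^{-i\pi/4}F_n(-s)q(\alpha+\pi)q(\beta+\pi)}{\sqrt{2\pi}}+o(1).
\]
Now $q^2$ is the Fej\'er kernel, so $q(\alpha)^2\,d\alpha/2\pi\to\delta_0$ and $\int|q(\alpha)q(\alpha+\pi)|\,d\alpha\to0$. As $k_\pi a_sk_\pi=a_{-s}$, the lemma follows.
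\end{proof}

\section{Separation of triple products}\label{separation}

\begin{proposition}\label{disjoint}
Let $f,f'\in C^\infty(Y)$ be unit vectors of mean zero that are eigenfunctions of $\Omega$ and of all $T_p$ with $p\nmid N$. If their Casimir eigenvalues differ, then the matrix $A_{kj}=|M(f)_{kj}M(f')_{kj}|$ has operator norm $o(1)$.
\end{proposition}

\begin{proof}
Fix a finite set $\mathcal P$ of primes not dividing $N$, over which all sums in $p$ will run. We take $T$ large in terms of $\mathcal P$. Implied constants do not depend on $\mathcal P$. Put
\[
\delta_p=\frac{\lambda_f(p)-\lambda_{f'}(p)}{\sqrt{p+1}},\qquad D=\sum_p\delta_p^2,\qquad D_j=\sum_p\delta_p^2\lambda_j(p)^2 .
\]
By \eqref{RS} we can make $D$ as large as we like.

Fix $j\in J$, and let $e\in\{1,2\}$. The numbers $m_f(n)=d_n^{-1/2}\lambda_f(n)\lambda_j(n)$ are multiplicative, and $m_f(p^i)\ll p^{-9i/32}$ for $i\le4$ by \eqref{KS}. For real $x_p$, put $Q=\sum_px_p(T_{p^e}-m_f(p^e))$. We expand $\ip{Q^2(f\psi_j)}{f\psi_j}$ using \eqref{hecke} and Lemma \ref{twisted}. The coefficient of $x_px_{p'}$ is $o(1)$ if $p\ne p'$, and $O(1)$ if $p=p'$. The $\psi_k$ are orthonormal eigenvectors of $Q$, so Bessel's inequality gives
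\begin{equation}\label{variance}
\sum_k|M(f)_{kj}|^2\Big(\sum_px_p\big(\lambda_k(p^e)-m_f(p^e)\big)\Big)^2\ll\sum_px_p^2 .
\end{equation}
This is uniform in $j$ and $(x_p)$, and it also holds for $f'$.

First take $e=1$ and $x_p=\delta_p\lambda_j(p)$. Then $\sum x_p^2=D_j$, and the inner sums in \eqref{variance} for $f$ and $f'$ differ by exactly $D_j$. The columns of $M(f)$ and $M(f')$ have bounded norm. The triangle inequality and Cauchy--Schwarz therefore give $D_j\sum_kA_{kj}\ll D_j^{1/2}$, so
\begin{equation}\label{good}
\sum_kA_{kj}\ll\min(1,D_j^{-1/2}).
\end{equation}

Call an index $j$ \emph{bad} if $D_j<D/2$, and \emph{good} otherwise. We cannot rule out bad indices, but we can show that they receive little mass from any $j$. By \eqref{hecke}, we have $D_k-D=\sum_pc_p\delta_p^2\lambda_k(p^2)$. Take $e=2$ and $x_p=c_p\delta_p^2\ll p^{-25/32}$. Then $\sum x_p^2$ and $\sum x_p|m_f(p^2)|$ are both $O(1)$, so \eqref{variance} gives $\sum_k|M(f)_{kj}|^2(D_k-D)^2\ll1$. By Cauchy--Schwarz, for every $j$,
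\begin{equation}\label{bad}
\sum_{k\text{ bad}}A_{kj}\ll D^{-1}.
\end{equation}

Replacing $f,f'$ by their conjugates transposes $A$, so \eqref{good} also holds with $j$ and $k$ interchanged. Split $A$ into three parts: $j$ good; $j$ bad and $k$ good; both bad. In each part the sums in one direction are $O(D^{-1/2})$, by \eqref{good} or \eqref{bad}, and the sums in the other direction are $O(1)$. Schur's test gives $\|A\|\ll D^{-1/4}$.
\end{proof}

\begin{lemma}\label{pde}
Every limit $\mu$ of the measures $\mu_b$ satisfies
\begin{equation}\label{casimir}
\mu\big((\Omega_1-\Omega_2)\Phi\big)=0\qquad\text{for all }\Phi\in C^\infty(Y\times Y).
\end{equation}
\end{lemma}

\begin{proof}
The operator $\Omega+2Z^2$ is elliptic. So the constant function, together with the mean zero joint eigenfunctions of $\Omega$, $Z$ and the $T_p$, spans a dense subspace of $C^\infty(Y)$. It suffices to show that $\mu(f\otimes\overline{f'})=0$ for two such functions with different Casimir eigenvalues. If one is constant, this follows from Lemma \ref{isjoining}. Otherwise \eqref{HSform} gives $|\mu_b(f\otimes\overline{f'})|\le\|A\|$, and Proposition \ref{disjoint} applies.
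\end{proof}

\section{Rigidity of joinings}\label{joinings}

We use two facts about the horocycle flow $\exp(\R U)$ on $Y$. It is uniquely ergodic \cite{Fu}. By Ratner's theorem \cite{Ra}, its ergodic self-joinings are $\mu_Y\times\mu_Y$ and the finite cover joinings attached to elements of the commensurator. In our notation, the latter are the images of $\mu_{n,0}$ under $(x,y)\mapsto(x,y\exp(vU))$, where $n>0$ and $v\in\R$.

\begin{proposition}\label{rigidity}
Let $\mu$ be a probability measure on $Y\times Y$ with both marginals $\mu_Y$. Suppose that $\mu$ is invariant under $(a_t,a_t)$ and satisfies \eqref{casimir}. Then there are $c\ge0$ and positive measures $\nu_n$ on $\R$ such that
\begin{equation}\label{decomposition}
\mu=c\,\mu_Y\times\mu_Y+\sum_{n\in\NN}\int_\R\mu_{n,s}\,d\nu_n(s).
\end{equation}
\end{proposition}

\begin{proof}
Write $\Phi_t(x,y)=\Phi(xa_t,ya_t)$. Then $U_i(\Phi_t)=e^{-t}(U_i\Phi)_t$ and $V_i(\Phi_t)=e^t(V_i\Phi)_t$, while $H_i$ and $\Omega_i$ commute with the flow. The product rule for $\Omega$ reads
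\[
\Omega(\Phi\Phi')=(\Omega\Phi)\Phi'+\Phi\,\Omega\Phi'+2H\Phi\,H\Phi'+U\Phi\,V\Phi'+V\Phi\,U\Phi'.
\]
Let $\chi,\eta,\xi\in C^\infty(Y\times Y)$ be real, and let $s,t\ge0$. Apply \eqref{casimir} to $\chi_{-s}\,\eta\,\xi_t$. The terms in which $U_i$ falls on $\chi_{-s}$ and $V_i$ falls on $\xi_t$ carry a factor $e^{s+t}$, and all other terms are $O(e^s+e^t)$. Hence
\[
\int\eta\,\big[(U_1\chi)_{-s}(V_1\xi)_t-(U_2\chi)_{-s}(V_2\xi)_t\big]\,d\mu\ll e^{-s}+e^{-t}.
\]
Average over $(s,t)\in[0,S]^2$ and let $S\to\infty$. If $\E$ denotes conditional expectation on the invariant sets, the mean ergodic theorem gives
\[
\int\eta\,\big[\E(U_1\chi)\E(V_1\xi)-\E(U_2\chi)\E(V_2\xi)\big]\,d\mu=0 .
\]
Since $\eta$ is arbitrary, the bracket vanishes almost everywhere. Letting $\chi$ and $\xi$ run through a countable dense set, we see that almost every ergodic component $\mu'$ of $\mu$ satisfies
\begin{equation}\label{isotropic}
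\mu'(U_1\chi)\,\mu'(V_1\xi)=\mu'(U_2\chi)\,\mu'(V_2\xi)\qquad\text{for all }\chi,\xi .
\end{equation}
Since $\mu_Y$ is ergodic for the geodesic flow, almost every $\mu'$ also has marginals $\mu_Y$.

If $\mu'(V_1\xi)=0$ for all $\xi$, then $\mu'$ is invariant under the flow of $V_1$. Otherwise \eqref{isotropic} shows that $\mu'$ is invariant under the flow of $U_1+\tau U_2$ for some $\tau\in\R$. In the first case, and also when $\tau=0$, unique ergodicity of the horocycle flows gives $\mu'=\mu_Y\times\mu_Y$.

Suppose that $\tau\ne0$. The maps $(x,y)\mapsto(x,ya_s)$ and $(x,y)\mapsto(\gamma_{-1}\cdot x,y)$ commute with $(a_t,a_t)$ and permute the measures $\mu_{n,s}$. They multiply $\tau$ by an arbitrary positive number and by $-1$, respectively. So we may assume that $\tau=1$, which means that $\mu'$ is a self-joining of the horocycle flow.

Decompose $\mu'$ according to Ratner's theorem. The parameter $v$ of a finite cover joining is determined by the stabiliser of the joining, and $(a_t,a_t)$ dilates it. By uniqueness of the ergodic decomposition, the distribution of $v$ is a finite measure invariant under dilations. Thus $v=0$ almost surely, and $\mu'$ is a convex combination of $\mu_Y\times\mu_Y$ and the $\mu_{n,0}$. Being ergodic, it equals one of them. Integrating over the components gives \eqref{decomposition}.
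\end{proof}

\section{The singular part}\label{singular}

\begin{proposition}\label{weights}
Assume \eqref{kappa}, and suppose that $\mu_b$ converges to a measure $\mu$ of the form \eqref{decomposition}. Then $d\nu_n=\kappa_n(s)\,ds$ for all $n\in\NN$.
\end{proposition}

\begin{proof}
Replacing $b_j$ by $\lambda_j(-1)b_j$ replaces $\Psi(x,y)$ by $\Psi(\gamma_{-1}\cdot x,y)$. This interchanges $n$ and $-n$ in both $\nu_n$ and $\kappa_n$, so we may assume that $n>0$. For $g\in G$, define a function on $Y_n$ by
\[
\beta_{n,g}(x)=d_n^{1/2}\Psi(\gamma_nx,xg).
\]
Its mean is $P_n(g)$. Define a Radon measure on $G$ by
\[
\sigma_n(w)=\int_{Y\times Y}\sum_{\gamma\in\OO(n)}w(x^{-1}\gamma y)\,d\mu(x,y).
\]
For $w\in C_c(G)$ the integrand is continuous. Unfolding its integral against $\mu_b$, we get
\begin{equation}\label{unfold}
\int_Gw(g)\|\beta_{n,g}\|^2\,dg\to\sigma_n(w).
\end{equation}

The restriction of $\sigma_n$ to the subgroup $\{a_s\}\cong\R$ is $\nu_n$. Indeed, $\mu_Y\times\mu_Y$ contributes a multiple of Haar measure, which gives this subgroup no mass. For $\mu_{n',s}$ we have $(x,y)=(\gamma'\cdot z,za_s)$ with $\gamma'\in\OO(n')$. If $x^{-1}\gamma y$ is diagonal, then so is $z^{-1}\gamma'^{-1}\gamma z$. For almost every $z$ this forces $\gamma=\gamma'$, and then $n'=n$ and $x^{-1}\gamma y=a_s$.

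Next we show that $\beta_{n,g}$ is close to its mean. Let $p\nmid nN$. Given $x\in Y_n$, let $(x_v)$ be its $p$-Hecke tree, with root $x_o=x$, and put $\Theta(v,v')=d_n^{1/2}\Psi(\gamma_nx_v,x_{v'}g)$. Since $(T_p\otimes1)\Psi=(1\otimes T_p)\Psi$, the adjacency operator of the tree has the same effect on either variable of $\Theta$. Summing this relation over the pairs $(v,o)$ with $v\sim o$ gives
\[
(p+1)\Theta(o,o)-\sum_{v\sim o}\Theta(v,v)=\sum_{\substack{v,v'\sim o\\ v\ne v'}}\Theta(v,v')-\sum_{\mathrm{dist}(v,o)=2}\Theta(v,o).
\]
Each sum on the right has $p(p+1)$ terms. By reversibility of the Hecke walk, a random term of either sum involves a uniformly distributed pair of points at distance two. So in each sum the total of the $|\Theta|^2$ has mean $\|\beta_{np^2,g}\|^2$ over $x\in Y_n$. Cauchy--Schwarz now gives
\[
\big\|\beta_{n,g}-(p+1)^{-1/2}T_p\beta_{n,g}\big\|\le2\|\beta_{np^2,g}\|.
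\]
For large $p$, the operator $(p+1)^{-1/2}T_p$ has norm at most $\frac12$ on functions of mean zero, by \eqref{KS}. Therefore
\[
0\le\|\beta_{n,g}\|^2-|P_n(g)|^2\le16\,\|\beta_{np^2,g}\|^2 .
\]
Let $T\to\infty$, using \eqref{unfold} and Lemma \ref{coefficient}, and restrict the resulting inequality of measures to $\{a_s\}$. We obtain
\[
0\le d\nu_n-\kappa_n(s)\,ds\le16\,d\nu_{np^2}.
\]
Since $\sum_p\nu_{np^2}(\R)\le1$, the proposition follows on letting $p\to\infty$.
\end{proof}

\section{Bounds for the form factors}\label{formfactors}

We combine the Kuznetsov formula with Weil's bound, as Iwaniec \cite{Iw} did for the prime geodesic theorem. We then remove the harmonic weights by the method of Kowalski and Michel \cite{KM}.

\begin{proposition}\label{expsum}
Let $T\to\infty$ and $t\to\infty$ with $t\le(4-\epsilon)\log T$. For every fixed $n\in\NN$ and complex-valued $h\in C_c(\R)$,
\begin{equation}\label{goal}
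\sum_j\lambda_j(n)h(r_j-T)e^{itr_j}=o(T).
\end{equation}
If $t\to\infty$ with $t\le(6-\epsilon)\log T$, the same holds with $T$ replaced by any $T'\in[T,2T]$ outside a set of measure $o(T)$, which does not depend on $n$ or $h$.
\end{proposition}

\begin{proof}
For a Maa{\ss} newform $f$ of level dividing $N$, let $a_f(l)$ be its normalised Fourier coefficients, and put $\omega_f=L(1,\sym^2f)^{-1}$. The data $z_f=(a_f(-1),(a_f(p))_p)$ lie in a fixed compact product of intervals, given by the Kim--Sarnak bound. The Jacquet--Langlands correspondence matches the nonconstant $u_j$ with the newforms of level $N$. It preserves the spectral parameter, and $\lambda_j(n)$ is a fixed polynomial in $z_f$.

\emph{Step 1: the Kuznetsov formula.} Let $q\mid N$, $0\le t\le6\log T$ and $1\le|l|,|l'|\le T^{1/10}$. Fix a small $\delta>0$. Let $\{g\}$ be an orthonormal basis of Maa{\ss} cusp forms for $\Gamma_0(q)$, with Fourier coefficients $\varrho_g(l)$. Put
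\[
\mathcal H(r)=\sum_\pm e^{-(\pm r-T)^2\pm itr},\qquad
\Sigma(l,l')=\sum_g\frac{\varrho_g(l)\overline{\varrho_g(l')}}{\cosh\pi r_g}\mathcal H(r_g).
\]
In the Kuznetsov formula \cite[Chapter 16]{IK}, the diagonal term is $\ll\delta_{l=l'}Te^{-t^2/4}$ and the Eisenstein term is $\ll T^\delta$. Up to a constant, the remaining term is
\[
\sum_{q\mid c}\frac{S(l,l';c)}c\int_\R\frac{J_{2ir}(x)}{\cosh\pi r}\,r\mathcal H(r)\,dr,\qquad x=\frac{4\pi\sqrt{|ll'|}}c,
\]
with $I_{2ir}$ in place of $J_{2ir}$ when $ll'<0$.

For $|\Re r|\ge T/2$ and bounded $\Im r$, both Bessel functions equal $(x/2)^{2ir}\Gamma(1+2ir)^{-1}(1+O(x^2/T))$. The Gaussian makes smaller $r$ negligible, and likewise the residues at the zeros of $\cosh\pi r$. Moving the contour to $\Im r=-A$, for a positive integer $A$, we bound the rest of the integral by $T^{1/2}(xe^{t/2}/T)^{2A}$. Taking $A$ large, we may discard the terms with $c>C=\sqrt{|ll'|}\,e^{t/2}T^{\delta-1}$. For the other terms we stay on the real line. Writing
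\[
\mathcal K(r)=\sum_{q\mid c,\ c\le C}S(l,l';c)c^{-1-2ir},
\]
we obtain
\begin{equation}\label{kuz}
\Sigma(l,l')\ll\delta_{l=l'}Te^{-t^2/4}+T^\delta+T^{1/2}\int_\R e^{-(|r|-T)^2}|\mathcal K(r)|\,dr .
\end{equation}

When $t=0$, the sum $\mathcal K$ is empty. By positivity, we deduce that for each fixed $W'$
\begin{equation}\label{sieve}
\sum_{|r_f-T|\le W'}\omega_f\Big|\sum_{1\le l\le T^{1/10}}\alpha_la_f(l)\Big|^2\ll T\sum_l|\alpha_l|^2 .
\end{equation}
Now fix $l$, take $l'=1$, and let $t\to\infty$. If $t\le(4-\epsilon)\log T$, Weil's bound gives $\mathcal K\ll C^{1/2+\delta}=o(T^{1/2})$. Hence $\Sigma(l,1)=o(T)$, and this remains true when $T$ is shifted by a bounded amount.

If $t\le(6-\epsilon)\log T$, we may use the same $C$ for all $T'\asymp T$. Weil's bound and the mean value theorem for Dirichlet polynomials give
\[
\int_{-3T}^{3T}|\mathcal K(r)|^2\,dr\ll(T+C)T^\delta\ll T^{2-\epsilon/4}
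\]
for $|l|\le\log T$, assuming as we may that $\epsilon\le1$. So for $T'\in[T,2T]$ outside a set of measure $o(T)$, the integral of $|\mathcal K|^2$ over $\big||r|-T'\big|\le\log T$ is at most $T^{1-\epsilon/8}$, for all these $l$ and all $q$. Then \eqref{kuz} gives $\Sigma(l,1)=o(T)$ at $T'$ and at its bounded shifts. From here on we write $T$ for $T'$ and treat the two cases together.

\emph{Step 2: newforms.} We claim that for $q\mid N$, continuous $\varphi$ and $h\in C_c(\R)$,
\begin{equation}\label{harmonic}
\sum_{f\text{ of level }q}\omega_f\,\varphi(z_f)h(r_f-T)e^{itr_f}=o(T).
\end{equation}
By \eqref{sieve}, the weights $\omega_f$ have total mass $O(T)$ in a unit window at height $T$. The functions $a_f(l)$ span the polynomials in $z_f$, and the translates of $e^{-r^2}$ span a dense subspace of the Schwartz space. So the claim is equivalent to its analogue in which $\varphi(z_f)=a_f(l)$ and $h$ is a translate of $e^{-r^2}$.

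We use the standard orthonormal basis of oldforms \cite[\S2]{ILS}, whose construction is the same for Maa{\ss} forms. The oldclass of a newform $f$ of level $q'\mid q$ contributes $\omega_f\varphi_{l,q'}(z_f)\mathcal H(r_f)$ to $\Sigma(l,1)$, where $\varphi_{l,q'}$ is continuous. Moreover $\varphi_{l,q}(z_f)$ is a nonzero constant times $a_f(l)$. The claim now follows from Step 1 by induction on $q$.

\emph{Step 3: removal of the weights.} Let $f$ run through the newforms of level $N$ with $r_f=T+O(1)$. Since $N$ is squarefree, their symmetric squares are distinct cuspidal representations of $\mathrm{GL}_3$. By \cite{TZ}, the $L$-functions of all cuspidal representations of $\mathrm{GL}_3$ of conductor $T^{O(1)}$ have in total $\ll T^{O(1-\sigma)}$ zeros with $\Re s\ge\sigma$ and $|\Im s|\le T$.

So there is $\eta>0$ such that, for all but $O(T^{1/2})$ of our forms, $L(s,\sym^2f)$ has no zero with $\Re s\ge1-2\eta$ and $|\Im s|\le T$. The Borel--Carath\'eodory and three circles theorems then give $L(s,\sym^2f)\ll T^{o(1)}$ for $\Re s\ge1-\eta$ and $|\Im s|\le T/2$. Let $w$ be smooth, equal to $1$ near $0$ and to $0$ on $[1,\infty)$. By Mellin inversion, these forms satisfy
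\[
\omega_f^{-1}=\zeta^{(N)}(2)\sum_{l\ge1}\frac{a_f(l^2)}l\,w\big(lT^{-1/20}\big)+o(1),
\]
where $\zeta^{(N)}$ omits the Euler factors at the primes dividing $N$.

For fixed $P$, put $\varphi_P(z_f)=\zeta^{(N)}(2)\sum_{l\le P}a_f(l^2)/l$. We apply Cauchy--Schwarz and \eqref{sieve} to the terms with $l>P$, and we use $\omega_f\ll T^\delta$ from \cite{HL} for the exceptional forms. This gives
\[
\sum_f|1-\omega_f\varphi_P(z_f)|\ll TP^{-1/2}+o(T).
\]
Together with \eqref{harmonic}, this bounds the sum in \eqref{goal} by $O(TP^{-1/2})+o(T)$. As $P$ is arbitrary, the proof is complete.
\end{proof}

\section{Proofs of Theorem \ref{main} and Theorem \ref{times}}\label{proofs}

\subsection{Proof of Theorem \ref{main}}
Let $\mu$ be a limit point of the measures $\mu_b$. By Lemmas \ref{isjoining} and \ref{pde} and Proposition \ref{rigidity}, it has the form \eqref{decomposition}. Proposition \ref{weights} gives $d\nu_n=\kappa_n\,ds$, and comparing total masses gives $c=1-\kappa$. So there is only one limit point, and \eqref{classification} holds.

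For smooth $\phi$ on $X$, Lemma \ref{egorov} gives $M(\phi)=M_{0,0}(\phi)+o(1)$. This extends to continuous $\phi$ by uniform approximation. By \eqref{HSform}, the left side of \eqref{base} is therefore $\mu_b(\phi_1\otimes\overline{\phi_2})+o(1)$, and \eqref{base} follows from \eqref{classification}. \qed

\subsection{Proof of Theorem \ref{times}}
Weyl's law gives $\sum_jh(r_j-T)^2\asymp T$. If $b$ is the unit vector proportional to $h(r_j-T)e^{itr_j}$, then $C_T(t)$ is the left side of \eqref{base}.

For (1), take any sequence of pairs $(T,t)$ with $T\to\infty$, and pass to a subsequence satisfying \eqref{kappa}. The function $T_n\phi_1$ is a multiple of $\phi_1$, and $\phi_1,\phi_2$ generate orthogonal representations of $G$. So the right side of \eqref{base} is zero.

For (2), fix $s$ and apply Proposition \ref{expsum} to the function $h(r)e^{-isr}$. This gives $F_n(s)\to0$ for all $n$ and $s$. Hence every $\kappa_n$ vanishes, and $C_T(t)\to0$.

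For (3), the same argument shows that $C_{T'}(t)\to0$ along every sequence of $T'$ outside the exceptional sets of Proposition \ref{expsum}. These sets have measure $o(T)$, and $|C_{T'}(t)|\le\|\phi_1\|_\infty\|\phi_2\|_\infty$ for all $T'$. \qed

\end{document}
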